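# Planar spectral partitions beyond Faber–Krahn, Pleijel's constant, and a honeycomb theorem for conformal radii

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $k$ disjoint open subsets of a planar region $\Omega$ satisfy $|\Omega|\sum\lambda_1(\Omega_i)\ge(18.32-o(1))k^2$, with no assumption on their shape or topology. The Faber–Krahn inequality gives the constant $18.168$, and the honeycomb conjecture predicts $18.590$. As a consequence, the constant in Pleijel's nodal domain theorem drops from $0.6916\ldots$ to below $0.686$. We also prove the sharp honeycomb theorem for conformal radii of arbitrary cells.

## 1. Introduction

Tilli and Zucco [TZ] determined the asymptotics of optimal spectral partitions of an interval. The central problem of this kind is the planar one. Let $\lambda_1$ be the first Dirichlet eigenvalue, and put
$$S_k(\Omega)=\inf\Big\{\sum_{i=1}^k\lambda_1(\Omega_i):\ \Omega_1,\dots,\Omega_k\subset\Omega\text{ disjoint and open}\Big\}.$$
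Then $|\Omega|S_k(\Omega)/k^2$ tends to a constant $c_*$ independent of $\Omega$ (Geng–Lin [GL]; Cen [Ce] gives rates). Let $j=2.4048\ldots$ be the first zero of $J_0$, and let $H$ be the regular hexagon of area one. The Faber–Krahn inequality and the hexagonal tiling give
$$18.168\ldots=\pi j^2\le c_*\le\lambda_1(H)=18.590\ldots$$
The honeycomb conjecture of Caffarelli–Lin [CL] and van den Berg (see [HHT]) says that $c_*=\lambda_1(H)$, and makes the same prediction for the largest $\lambda_1(\Omega_i)$ in place of the mean.

### Previous results

- The lower bound $\pi j^2$ gives Pleijel's theorem [Pl]. If $\nu_n$ is the number of nodal domains of an $n$-th eigenfunction, then $\limsup\nu_n/n\le4/j^2=0.6916\ldots$
- Bourgain [Bo] improved the lower bound for the largest $\lambda_1(\Omega_i)$, and hence Pleijel's constant, by an amount of order $10^{-9}$. Steinerberger [St] obtained a non-explicit improvement, which also applies to the sum. To my knowledge these are the best results for general cells. See [HH] for a survey.
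- For *convex* cells, Bucur, Fragalà, Velichkov and Verzini [BFVV] reduced the conjecture to inequalities for polygons. Wang [Wa] and Li [Li] have now proved the polygonal Faber–Krahn inequality, and Li deduces the hexagonal bound for convex polygonal partitions. This does not bound $c_*$ from below, since optimal cells and nodal domains need not be convex.
- Without convexity, honeycomb theorems are known for the perimeter (Hales [Ha]), and for the largest Cheeger constant or Robin eigenvalue (Bucur–Fragalà [BF]).

### New results

A *packing* of a flat torus $T=\mathbb C/L$ is a finite family of nonempty bounded open subsets of $\mathbb C$ all of whose $L$-translates are pairwise disjoint. Disjoint open subsets of a parallelogram are an example.

**Theorem 1.** *Every packing $\Omega_1,\dots,\Omega_k$ of a flat torus $T$ satisfies*
$$|T|\sum_{i=1}^k\lambda_1(\Omega_i)\ge18.32\,k^2 .$$
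*For every bounded open $\Omega\subset\mathbb R^2$ with $|\partial\Omega|=0$, we have $\liminf_{k\to\infty}|\Omega|S_k(\Omega)/k^2\ge18.32$.*

**Corollary 2.** *For such $\Omega$, the Dirichlet eigenfunctions satisfy*
$$\limsup_{n\to\infty}\frac{\nu_n}{n}\le\frac{4\pi}{18.32}<0.686 .$$

The conformal (inner) radius $r(D,z_0)$ of a bounded domain is defined through its Green function, by $g(z)=\log\big(r(D,z_0)/|z-z_0|\big)+o(1)$ as $z\to z_0$. Let $r_H$ be the conformal radius of $H$ at its centre.

**Theorem 3.** *If the domains $D_1,\dots,D_k$ form a packing of $T$ and $z_i\in D_i$, then*
$$\Big(\prod_{i=1}^k r(D_i,z_i)\Big)^{1/k}\le r_H\sqrt{|T|/k}.$$
*Equality holds for a tiling by congruent regular hexagons with centres $z_i$.*

I do not prove the honeycomb conjecture for $\lambda_1$. Theorem 1 closes a little more than a third of the gap. Theorem 3 proves the conjecture exactly when $\lambda_1(D)$ is replaced by its Pólya–Szegő majorant $j^2/\max_z r(D,z)^2$ [PS], which equals $18.61$ on $H$ to two decimals.

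Theorem 1 is proved in three steps. Section 2 improves Carleman's inequality for a ring, on average over a packing. Section 3 bounds $\lambda_1$ in terms of rings. Section 4 removes cells that surround other cells. Theorem 3 is proved independently in Section 5. The numerical checks require only a calculator and standard tables.

**Notation.** We write
$$a(E)=|E|/\pi,\qquad \mu(D)=j^2/\lambda_1(D),$$
so that the Faber–Krahn inequality reads $\mu(D)\le a(D)$. The measure $da$ is Lebesgue measure divided by $\pi$. A ring has *modulus* $M$ if it is conformal to $\{e^{-M}<|z|<1\}$.

## 2. Packings of rings

Carleman's inequality says that $a(D)\ge a(K)e^{2M}$ if $D\setminus K$ is a ring of modulus $M$. We gain a definite amount per ring in a packing.

Put $\beta=0.096$ and $\varphi(X)=X-\beta(1-X)_+$. For $M\ge0$ let $d=M/2-0.023$ and
$$\eta(M)=\begin{cases}0.000133\,d^{-2},& d\ge1/8,\\ 0.008512+\tfrac12\beta^2\,(d^{-1}-8),&0<d\le1/8,\\ +\infty,&d\le0.\end{cases}$$
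The function $\eta$ is nonincreasing. For a Jordan domain $D$ define
$$y(D)=\sup\big\{a(K)e^{2M}-\eta(M)\big\}.$$
Here $K\subset D$ ranges over closed Jordan domains with analytic boundary, and $M$ is at most the modulus of $D\setminus K$. Shrinking $K$ along the level curves of a Green function shows that $y(D)>0$.

**Proposition 4.** *If Jordan domains $D_1,\dots,D_k$ form a packing of $T$, then*
$$\sum_{i=1}^k\big(\varphi(y(D_i))+0.0209\big)\le a(T).$$

As in Hales's proof [Ha], we use Euler's formula together with terms that cancel across edges.

### 2.1. An inequality for one edge

On $[-\frac12,\frac12]$ define an odd and an even function, both vanishing at the endpoints:
$$P(t)=\frac\beta2\sum_{n\ge1}\frac{(-1)^{n+1}}{n^2}\sin2\pi nt,\qquad Q(t)=\beta\cos(2\pi t)\,\mathbf 1_{|t|\le1/4}.$$
For $0<\ell\le1$ and $d>0$ put
$$G_P=4\ell\int P(t)\sin(2\pi\ell t)\,dt,\qquad C_P=\frac{\beta^2}4\sum_{n\ge1}\frac{\coth(nd/\ell)}{n^3},$$
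$$G_Q=4\ell\int Q(t)\cos(2\pi\ell t)\,dt,\qquad C_Q=\frac{\beta^2}2\coth(d/\ell).$$

**Lemma 5.** *For $(G,C)=(G_P,C_P)$ or $(G_Q,C_Q)$, and every $R\ge0$,*
$$RG-C+\tfrac1{120}\ge\ell\,\big(0.0709-\eta(M)-\beta(1-R)_+\big).$$

*Proof.* Termwise integration and the product formula for the sine give
$$G_P=2\beta\ell^2\sum_{n\ge1}\frac1{n^3}\prod_{m\ne n}\Big(1-\frac{\ell^2}{m^2}\Big).\tag{1}$$
All terms are nonnegative. The first equals $2\beta\ell\sin(\pi\ell)/(\pi(1-\ell^2))$. Since $\sin\pi s\ge\pi s(1-s/2)$ for $0\le s\le0.3$, it follows that $G_P\ge\beta\ell$ when $\ell\ge0.7$. Also $G_Q\ge\beta\ell$ for all $\ell$, because $\cos2\pi\ell t\ge\cos2\pi t$ on the support of $Q$.

Let $\tilde G=\min(G,\beta\ell)$. Then $RG\ge\tilde G-\beta\ell(1-R)_+$, so it suffices to prove
$$\tilde G-C+\tfrac1{120}\ge\ell\,(0.0709-\eta(M)).\tag{2}$$
The function $\coth s-1/s$ is increasing. Hence for $d\le1/8$ we have $C(d)\le C(1/8)+\frac12\beta^2\ell(d^{-1}-8)$, and it is enough to prove (2) for $d\ge1/8$.

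Suppose first that $\tilde G=\beta\ell$. Since $C\le\frac12\beta^2(1+\ell/d)$ and $\ell\le1$, the left side of (2) is at least $\ell(0.0997-0.004608/d)$. This exceeds $\ell(0.0709-0.000133/d^2)$ when $1/d\le8$.

Otherwise $\tilde G=G_P$, $C=C_P$ and $\ell\le0.7$. Use $\prod(1-s_m)\ge1-\sum s_m$ in (1), and $\coth s\le1+0.324/s^2$ in $C_P$. The left side of (2) is then at least
$$\tfrac1{120}-\tfrac{\beta^2}4\zeta(3)+\Big(2\beta\zeta(3)-\frac{0.081\,\beta^2\zeta(5)}{d^2}\Big)\ell^2-2\beta\big(\zeta(2)\zeta(3)-\zeta(5)\big)\ell^4 .$$
So we must check that
$$\frac{0.005563}{\ell}+\Big(0.23079-\frac{0.000775}{d^2}\Big)\ell-0.18056\,\ell^3\ge0.0709-\frac{0.000133}{d^2}.$$
Both sides are affine in $d^{-2}\in[0,64]$, so only the two endpoint values matter. In each case the left side has a single local minimum in $\ell>0$:

| $d^{-2}$ | local minimum | value at $\ell=0.7$ | right side |
|---|---|---|---|
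| $0$ | $0.07095\ldots$ at $\ell\approx0.160$ | $>0.10$ | $0.0709$ |
| $64$ | $0.06244\ldots$ at $\ell\approx0.185$ | $>0.07$ | $0.062388$ |

This proves (2). ∎

### 2.2. Proof of Proposition 4

Choose admissible pairs $(K_i,M_i)$ with $\eta(M_i)<\infty$. Since $\varphi$ has slope at least one, it suffices to prove
$$\sum_i\Big(\varphi\big(a(K_i)e^{2M_i}\big)-\eta(M_i)+0.0209\Big)\le a(T).\tag{3}$$

**Step 1: replacing the rings.** We use the solution of the moduli problem [Str, §§20–21].

> **Strebel's theorem.** Let $A_1,\dots,A_k$ be disjoint rings in a compact bordered Riemann surface, with homotopically nontrivial and pairwise non-homotopic core curves. There is a holomorphic quadratic differential $q\not\equiv0$, with horizontal boundary, whose noncritical trajectories are closed and fill $k$ rings $A_i'$ homotopic to the $A_i$. Moreover $\operatorname{mod}A_i'=\rho\operatorname{mod}A_i$ for all $i$, with some $\rho\ge1$.

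Apply this to the rings $D_i\setminus K_i$ in the torus with the $K_i$ removed. A closed trajectory of $A_i'$ and the curve $\partial K_i$ bound an annulus. By Gauss–Bonnet, $q$ has no zeros in its closure. Thus $D_i'=K_i\cup A_i'$ is an open disc.

The discs $D_i'$ are the faces of a finite graph on $T$. Its vertices are the zeros of $q$ and have degree at least three. By Euler's formula it has at most $3k$ edges. Each edge has two *sides*, so there are at most $6k$ sides.

Fix $i$ and drop it from the notation. Parametrize a lift of $A'$ conformally by
$$f(w)=\sum_{m\in\mathbb Z}c_me^{imw},\qquad w=\theta+is,\quad 0<s<\operatorname{mod}A',$$
with $s=0$ corresponding to the graph. The map $f$ extends analytically across $s=0$ except at the vertices, where it behaves like a positive power. The sides of $D'$ divide the circle $s=0$ into arcs
$$\theta=\theta_0+2\pi\ell t,\qquad |t|\le\tfrac12,$$
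and the numbers $\ell$ sum to one.

The parameter $t$ is proportional to $|q|^{1/2}$-length. Therefore **the parameters on the two sides of an edge are related by $t'=-t$**. This is the purpose of Step 1.

**Step 2: the area of one face.** Put $R=|c_1|$ and $h=f-c_1e^{iw}$. Let $K'\supset K$ be the region enclosed by the curve $s=M$, and put $X=a(K')e^{2M}$. The area formula gives
$$a(D')=\sum m|c_m|^2,\qquad X=\sum m|c_m|^2e^{-2(m-1)M},$$
$$\frac1\pi\iint_{0<s<d}|h'|^2=\sum_{m\ne1}m|c_m|^2(1-e^{-2md}).$$
For $m\ge2$ we have $(1+\beta)e^{-2(m-1)M}\le e^{-2md}$, since $\log(1+\beta)<0.092$. For $m<0$ we have $m(1-e^{-2(m-1)M})\ge m(1-e^{-2md})$. Finally, $(X-R^2)_+\le\sum_{m\ge2}m|c_m|^2e^{-2(m-1)M}$. Hence
$$a(D')\ge X+\beta(X-R^2)_++\frac1\pi\iint_{0<s<d}|h'|^2.\tag{4}$$

**Step 3: terms that cancel.** For each side choose a unit complex number $\tau$ with $c_1e^{i\theta_0}=R\tau$. Let $\tau,\tau'$ belong to the two sides of one edge. Choose $\mathbf n$ with $\mathbf n^2=-\tau\tau'$, and assign $\mathbf n$ to the first side and $\mathbf n'=-\mathbf n$ to the second. On each side define
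$$e^{i\omega}=\bar{\mathbf n}\tau,\qquad \xi=P\cos\omega+Q\sin\omega,\qquad N(f)=-\frac2\pi\int_{\text{side}}\xi\;d\operatorname{Re}(\bar{\mathbf n}f).$$
Then $e^{i\omega'}=e^{-i\omega}$, so $\xi'(-t)=-\xi(t)$. On passing to the other side, $\xi$, $\mathbf n$ and the orientation all change sign. Thus the sum of $N(f)$ over all sides of all faces is zero.

We now estimate $N(f)=N(c_1e^{iw})+N(h)$ on one side. Since $\operatorname{Re}(\bar{\mathbf n}c_1e^{i\theta})=R\cos(\omega+2\pi\ell t)$, parity gives
$$N(c_1e^{iw})=R\,(G_P\cos^2\omega+G_Q\sin^2\omega).$$

Let $\Pi$ be the rectangle $\{|t|<\frac12,\ 0<s<d\}$ in the $w$-plane. Extend $P$ harmonically to $\Pi$, with zero values on the other three sides. Extend $Q$ in the same way to the middle half $\{|t|<\frac14\}$ of $\Pi$, and by zero elsewhere. These extensions have Dirichlet integrals $\pi C_P$ and $\pi C_Q$, and they are orthogonal by parity. By Stokes' theorem,
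$$|N(h)|\le\frac2\pi\iint_\Pi|\nabla\xi|\,|h'|\le C_P\cos^2\omega+C_Q\sin^2\omega+\frac1\pi\iint_\Pi|h'|^2 .$$
Lemma 5 therefore gives
$$N(f)+\frac1\pi\iint_\Pi|h'|^2+\frac1{120}\ge\ell\,\big(0.0709-\eta(M)-\beta(1-R)_+\big).$$

Sum over the $n$ sides of $D'$ and use (4). Since $(1-R)_+\le(1-R^2)_+\le(1-X)_++(X-R^2)_+$, we obtain
$$a(D')+\sum_{\text{sides}}N(f)+\frac n{120}\ge\varphi(X)+0.0709-\eta(M).$$
Now sum over the faces. The terms $N(f)$ cancel, the terms $n/120$ add up to at most $0.05k$, and $X\ge a(K)e^{2M}$. This proves (3). ∎

## 3. From eigenvalues to rings

For a smooth bounded domain $D$, let $\hat D$ be the Jordan domain obtained by filling its holes.

**Proposition 6.** *Put $A=a(D)$, $\mu=\mu(D)$ and $y=\min(y(\hat D),A)$. Then*
$$\mu\le\tfrac12(A+y)+0.0044 .$$
*If $\mu\ge3/4$, the constant $0.0044$ can be replaced by $0.0012$.*

This is an isocapacitary estimate in the spirit of Maz'ya. The difficulty is that $y$ controls only connected sets, whereas superlevel sets of an eigenfunction may be disconnected.

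*Proof.* Put $x=A-y\ge0$ and $\eta_x=\min(x,\eta)$. Let $u>0$ be the first eigenfunction, with eigenvalue $\lambda=j^2/\mu$. It is analytic and has no critical points near $\partial D$, so it has finitely many critical values.

**Step 1: the tree of level sets.** Call a component $C$ of a set $\{u>t\}$ a *core*. For $\tau\le t$ let $C_\tau$ be the component of $\{u>\tau\}$ containing $C$. Define the *depth* $m(C)$ and the number $X(C)$ by
$$m(C)=\frac2\lambda\int_0^t\Big(\int_{C_\tau}u\,da\Big)^{-1}d\tau,\qquad X(C)=a(C)e^{2m(C)}.$$
The cores containing a point $z$ are parametrized by their depth. We denote them by $C^m(z)$, where $0\le m<m(z)$.

At a regular level, $\int_{\partial C}|\nabla u|=\pi\lambda\int_Cu\,da$. The coarea formula, Cauchy–Schwarz and the isoperimetric inequality then give $-\frac{d}{dm}a(C)\ge2a(C)$ along each branch of the tree of cores. Total area does not increase at a branching. So for every $s\ge m(C)$,
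$$\sum_{C'\subset C,\ m(C')=s}X(C')\le X(C)\le A.\tag{5}$$

Let $C$ be a core at a regular level $t>0$, and let $K$ be the closure of $\hat C$. The outer boundaries of the $C_\tau$, for $0<\tau<t$, separate $K$ from $\partial\hat D$. Suppose a conformal metric $\varrho\,|dz|$ gives each of them length at least one. Then Cauchy–Schwarz and the coarea formula give $\int\varrho^2\ge m(C)/2\pi$. Hence $\hat D\setminus K$ has modulus at least $m(C)$. By (5) and the definition of $y$, all but finitely many cores satisfy
$$X(C)\le y+\eta_x(m(C)).\tag{6}$$

Finally, the definition of depth says exactly that $\mathcal Tu=\mu u$, where
$$\mathcal T\phi(z)=\frac{j^2}2\int_0^{m(z)}\int_{C^m(z)}\phi\,da\,dm .$$
The kernel of $\mathcal T$ is symmetric and nonnegative.

**Step 2: a bound for all $x$.** We claim that
$$\mu\le y+I(x),\qquad I(x)=\frac{j^2}2\int_0^\infty\eta_x(m)e^{-2m}\,dm.\tag{7}$$
By (6),
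$$\langle u,\mathcal Tu\rangle\le\frac{j^2}2\int_0^\infty(y+\eta_x(m))\,e^{-2m}\sum_{m(C)=m}\frac1{a(C)}\Big(\int_Cu\,da\Big)^2dm .$$
By Cauchy–Schwarz, the part containing $\eta_x$ is at most $I(x)\|u\|^2$. The other part is $y\langle u,\mathcal Su\rangle$, where
$$\mathcal S\phi(z)=\frac{j^2}2\int_0^{m(z)}\frac{e^{-2m}}{a(C^m(z))}\int_{C^m(z)}\phi\,da\,dm .$$
Let $U_0(m)=J_0(je^{-m})$, so that $U_0''=-j^2e^{-2m}U_0$. Take $\phi(z)=U_0(m(z))$. For a core of depth $m$, (5) gives
$$\frac{e^{-2m}}{a(C)}\int_C\phi\,da\le e^{-2m}U_0(m)+\int_m^\infty e^{-2s}U_0'(s)\,ds=\frac2{j^2}U_0'(m).$$
Thus $\mathcal S\phi\le\phi$, and Schur's test gives $\|\mathcal S\|\le1$. This proves (7).

**Step 3: a better bound for small $x$.** Put $W(m)=\big(U_0'(m)/U_0'(0)\big)^2$, which decreases from $1$ to $0$. Let $B(x)=\int_0^\infty\eta_x\,d(-W)$. We claim that if $x\le y$ and $I(x)<0.81y$, then
$$\mu\le\Big(1+\frac{x^2}{y^2}\Big)\Big(y+\frac{B(x)}{1-I(x)/(0.81y)}\Big).\tag{8}$$

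Let $b(m)=(y+\eta_x(m))e^{-2m}$, and consider the Sturm–Liouville problem
$$\Lambda=\max\Big\{\frac{j^2}2\int_0^\infty U^2\,d(-b):\ U(0)=0,\ \int_0^\infty U'^2=1\Big\}.$$
Its positive maximizer $U$ is increasing and bounded, and satisfies
$$b(m)U(m)+\int_m^\infty bU'=\frac{2\Lambda}{j^2}\,U'(m).$$
Put $\sigma(C)=\min(1,X(C)/y)$ and
$$\phi(z)=\int_0^{m(z)}U'(s)\,\sigma(C^s(z))\,ds .$$
For almost every $s\ge m(C)$ we have
$$\sum_{C'\subset C,\ m(C')=s}X(C')\sigma(C')\le\sigma(C)\Big(1+\frac{x^2}{y^2}\Big)\big(y+\eta_x(s)\big).\tag{9}$$
If $X(C)\le y$, this follows from (5). Otherwise $\sigma(C)=1$ and $\sum X(C')\le y+x$, and there are two cases.

- If some $X(C')$ exceeds $y$, it contributes at most $y+\eta_x(s)$, by (6). The others have sum at most $x$, so they contribute at most $x^2/y$.
- If none exceeds $y$, the sum is $\sum X(C')^2/y\le(y^2+x^2)/y$, by convexity.

By (6) we also have $a(C)\le\sigma(C)\,b(m(C))$. Together with (9) this gives
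$$\int_C\phi\,da\le\sigma(C)\Big(1+\frac{x^2}{y^2}\Big)\frac{2\Lambda}{j^2}\,U'(m(C)).$$
Hence $\mathcal T\phi\le(1+x^2/y^2)\Lambda\phi$. Pairing with $u$ gives $\mu\le(1+x^2/y^2)\Lambda$.

The quadratic form defining $\Lambda$ is $y\mathcal Q_0+\mathcal Q_1$, corresponding to the two terms of $b$. The form $\mathcal Q_0$ has top eigenvalue $1$, with eigenfunction $U_0$. Its next eigenvalue is $(j/j_{0,2})^2<0.19$, where $j_{0,2}$ is the second zero of $J_0$. The form $\mathcal Q_1$ is nonnegative, and its norm is at most $I(x)$ because $U(m)^2\le m\int U'^2$. On the normalized $U_0$ it takes the value $B(x)$, by integration by parts and the identity $\int U_0'^2=\frac12U_0'(0)^2$.

If $p$ is the norm of the component of $U$ orthogonal to $U_0$, then
$$\Lambda\le y(1-0.81p^2)+\big(\sqrt{B(x)}+p\sqrt{I(x)}\big)^2.$$
Maximizing over $p$ proves (8).

**Step 4: numerical values.** For every $M$,
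$$I(x)\le\frac{j^2}4(1-e^{-2M})\,x+\frac{j^2}2\int_M^\infty\eta(m)e^{-2m}\,dm .$$
The last term is a combination of exponential integrals. It equals $0.00429\ldots$ for $M=0.212$ and $0.01001\ldots$ for $M=0.146$. Taking also $M=\infty$, we get
$$I(x)\le\min\big(1.446x,\ \ 0.5x+0.0044,\ \ 0.367x+0.0101\big).\tag{10}$$
Since $y+x/2=\frac12(A+y)$, (7) and (10) prove the first assertion. They also prove the second when $x\ge0.07$.

Assume now that $\mu\ge3/4$ and $x\le0.07$. Then $I(x)\le0.036$, and (7) gives $y\ge0.71$. With $s=je^{-m}$ we have $W=\big(sJ_1(s)/jJ_1(j)\big)^2$, and the following values:

| $s$ | 1.8 | 1.7 | 1.6 | 1.5 | 1.4 | 1.2 | 1.0 |
|---|---|---|---|---|---|---|---|
| $W$, rounded | .7029 | .6189 | .5334 | .4494 | .3693 | .2294 | .1242 |
| $10^3\eta$, rounded up | 9.47 | 5.88 | 4.08 | 2.94 | 2.18 | 1.27 | 0.77 |

Bound $\eta_x$ by $x$ for $s\ge1.6$, or alternatively for $s\ge1.8$, and take the upper Riemann sum on the remaining range. This gives
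$$B(x)\le\min\big(x,\ \ 0.467x+0.00112,\ \ 0.298x+0.00243\big).$$
For $x\le0.01$, inequality (8) with $I(x)\le1.446x$ yields
$$\mu\le y+B(x)+4.1x^2\le y+\tfrac x2+0.0012 .$$
For $0.01\le x\le0.07$, inequality (8) with $I(x)\le0.036$ yields
$$\mu\le y+1.08\,(0.298x+0.00243)+1.41x^2\le y+\tfrac x2+0.0012 .$$
In both cases, once the linear bound for $B$ is inserted, convexity reduces the last inequality to the endpoints. ∎

## 4. Proof of Theorem 1 and Corollary 2

Put $\varepsilon=0.53$ and
$$F_0(\mu)=2.0385-\frac{1.015^2}{\mu},\qquad 
F(\mu)=\begin{cases}1.0085+1.06(\mu-1),&\mu\le1,\\ \mu+0.0085,&1\le\mu\le1.015,\\ F_0(\mu),&\mu\ge1.015.\end{cases}$$
The function $F$ is increasing and concave, and $F(0)<0$. The arithmetic–geometric mean inequality gives $F\ge F_0$. We shall prove that every packing satisfies
$$\sum_iF_0(\mu(\Omega_i))\le a(T).\tag{11}$$

**Step 1: one cell.** Every smooth bounded domain $D$ satisfies
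$$F(\mu(D))-\varepsilon a(D)\le(1-\varepsilon)\big(\varphi(y(\hat D))+0.0209\big).\tag{12}$$
To see this, use the notation of Proposition 6 and put $\mu'=\frac12(A+y)$. Since $y\le A$,
$$\varepsilon A+(1-\varepsilon)\big(\varphi(y)+0.0209\big)\ge\min\big(\mu',\ 1+1.04512(\mu'-1)\big)+0.009823 .$$
If $\mu\ge3/4$, then $\mu'\ge\mu-0.0012$, and the right side is at least $F(\mu)$. If $\mu<3/4$, then $\mu'\ge\mu-0.0044$. The same conclusion follows, because $(1.06-1.04512)(1-\mu)>0.0037$.

**Step 2: truncation.** To apply Proposition 4 we need the filled cells to be disjoint, so no cell may surround another. We arrange this by a truncation argument of the kind used for shape subsolutions [Bu].

By inner approximation, assume that each $\Omega_i$ is smooth and connected. Call $\Omega_i$ and its translates *retained* if $F_0(\mu(\Omega_i))>\varepsilon a(\Omega_i)$. We have $F_0(s)\le\varepsilon s$ for $s\le a_0:=0.595$. By Faber–Krahn, every retained cell therefore has $a(\Omega_i)>a_0$.

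Let $u>0$ be the first eigenfunction of a retained cell. For a function $v$ write $\mu(v)=j^2\int v^2/\int|\nabla v|^2$, and put
$$\Psi(t)=F\big(\mu((u-t)_+)\big)-\varepsilon\,a(\{u>t\}),\qquad0\le t<\max u .$$
This function is continuous, positive at $0$, and negative near $\max u$. Let $t_0$ be a maximum point.

*Claim. For regular values $t>t_0$, no retained cell lies in a hole of a component of $\{u>t\}$.*

Suppose that one does. The same is then true at every regular level between $t_0$ and $t$. Put $v=(u-t_0)_+$, $\mu=\mu(v)$ and $A=a(\{v>0\})$. Apply the isoperimetric inequality to the hole, and to the superlevel set with all its holes filled. As $\delta\to0$ through regular values of $v$, this gives
$$\operatorname{Per}(\{v>\delta\})^2\ge4\pi^2A\,\kappa(A)-o(1),\qquad\kappa(A)=\frac{(\sqrt{A+a_0}+\sqrt{a_0})^2}{A}.\tag{13}$$

Let $E=\int|\nabla v|^2$, and let $e_\delta$ and $s_\delta$ be the Dirichlet integral of $v$ over $\{0<v\le\delta\}$ and the area of this set. Then
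$$\mu((v-\delta)_+)\ge\mu\Big(1-2\delta\frac{\int v}{\int v^2}\Big)\Big(1+\frac{e_\delta}E\Big).$$
Let $F'$ be the left derivative of $F$ at $\mu$. The inequality $\Psi(t_0+\delta)\le\Psi(t_0)$ now implies
$$\frac{\mu e_\delta}E+\frac{\varepsilon s_\delta}{\pi F'}\le(2+o(1))\,\delta\mu\frac{\int v}{\int v^2}.$$
By Cauchy–Schwarz and the coarea formula, $\sqrt{e_\delta s_\delta}\ge\int_0^\delta\operatorname{Per}(\{v>s\})\,ds$. Apply the arithmetic–geometric mean inequality on the left, then use (13) and $(\int v)^2\le\pi A\int v^2$. The result is
$$\kappa(A)\le\frac{j^2F'}{4\varepsilon}<2.728\,F'.\tag{14}$$
We also have $\varepsilon A<F(\mu)$, because $\Psi(t_0)>0$. The function $\kappa$ is decreasing and exceeds $1$. We reach a contradiction in each of two cases.

- If $\mu\le1$, then $A<1.903$, so $\kappa(A)>2.9>2.728\cdot1.06$. This contradicts (14).
- If $\mu>1$, then $F'\le1$, and (14) forces $A>2.1$. Hence $F(\mu)>1.113$, which gives $F'<0.832$. Now (14) forces $A>3$. Hence $F(\mu)>1.59$ and $F'<0.2$. Then (14) gives $\kappa(A)<1$, which is impossible.

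This proves the claim.

**Step 3: summation.** Fix $\delta>0$. For each retained $\Omega_i$ choose a regular value $t>t_0$ with $\Psi(t)\ge\Psi(0)-\delta$. Choose a component $D_i$ of $\{u>t\}$ with $\mu(D_i)\ge\mu((u-t)_+)$. By (12),
$$F_0(\mu(\Omega_i))-\varepsilon a(\Omega_i)\le\Psi(0)\le(1-\varepsilon)\big(\varphi(y(\hat D_i))+0.0209\big)+\delta .$$

The $\hat D_i$ form a packing. Indeed, their translates have disjoint boundaries, so two that meet are nested. A translate of some $D_l$ would then lie in a hole of some $D_i$. By connectedness the corresponding translate of $\Omega_l$ would lie there too, contrary to the claim.

Cells that are not retained satisfy $F_0(\mu(\Omega_i))-\varepsilon a(\Omega_i)\le0$. Sum over all cells, and use Proposition 4 and $\sum a(\Omega_i)\le a(T)$. Letting $\delta\to0$ gives (11).

Now dilate so that $a(T)=1.01925\,k$. Then (11) reads $1.015^2\sum1/\mu(\Omega_i)\ge1.01925\,k$. Hence
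$$|T|\sum_i\lambda_1(\Omega_i)\ge\pi j^2\Big(\frac{1.01925}{1.015}\Big)^2k^2>18.32\,k^2 .$$

**Step 4: general regions.** We use a filling argument as in [GL, Ce]. Let $\gamma$ be the supremum of $\sum F_0(\mu(\Omega_i))/a(S)$ over all squares $S$ and all finite disjoint families in $S$. By (11), $0<\gamma\le1$.

Enclose $\Omega$ in a square $S$. For large $\rho$, fill $\rho(S\setminus\bar\Omega)$, up to area $o(\rho^2)$, with copies of a fixed square carrying a family of ratio at least $\gamma-\delta$. It follows that every disjoint family in $\rho\Omega$ satisfies
$$\sum F_0(\mu(\Omega_i))\le\big(\gamma\,a(\Omega)+\delta\,a(S)+o(1)\big)\rho^2 .$$
As $\delta$ is arbitrary, (11) holds in $\rho\Omega$ with right side $(1+o(1))\,a(\rho\Omega)$. The same dilation as above completes the proof of Theorem 1. ∎

*Proof of Corollary 2.* Each nodal domain of an $n$-th eigenfunction has first eigenvalue $\lambda_n$. Along any subsequence with $\nu_n\to\infty$, Theorem 1 gives $|\Omega|\lambda_n\ge(18.32-o(1))\nu_n$. Weyl's law $|\Omega|\lambda_n\sim4\pi n$ finishes the proof. ∎

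## 5. Proof of Theorem 3

We apply the length–area method on the Voronoi tessellation of the points $z_i+L$. The comparison of triangles in Step 1 follows Solynin's treatment of the conformal radius of polygons [So]. The function $Z$ below also appears in [Li].

Join each point to the vertices of its Voronoi polygon. By Euler's formula this divides $T$ into at most $6k$ triangles $\Delta$. Write $\pi x_\Delta$ for the apex angles, so that $\sum x_\Delta=2k$. The two triangles on a Voronoi edge are mirror images of each other.

**Step 1: one triangle.** Let $x=x_\Delta$. Let $\Phi$ map the sector $\{|z|<1,\ 0<\arg z<\pi x\}$ conformally onto $\Delta$, taking $0$ to the apex and the arc to the base. By the Schwarz–Christoffel formula,
$$|\Phi'(z)|=\rho_\Delta\,|1-z^{1/x}|^{-\alpha_1}|1+z^{1/x}|^{-\alpha_2},\qquad\alpha_1+\alpha_2=2x,$$
for some $\rho_\Delta>0$. Reflection in the bisector of the sector exchanges $\alpha_1$ and $\alpha_2$. By the arithmetic–geometric mean inequality, $|\Delta|=\int|\Phi'|^2$ is therefore at least its value for $\alpha_1=\alpha_2=x$. That value is the area of the isosceles triangle with apex angle $\pi x$ and legs $\rho_\Delta\int_0^1(1-t^{2/x})^{-x}dt$. Thus
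$$|\Delta|\ge\frac{\pi x}2\rho_\Delta^2\,Z(x),\qquad Z(x)=\frac{\Gamma(1+x/2)^2\,\Gamma(1-x)}{\Gamma(1-x/2)^2\,\Gamma(1+x)},\tag{15}$$
with equality for isosceles triangles. In particular $\pi r_H^2Z(1/3)=1$. The expansion
$$\log Z(x)=\sum_{n\ge3,\ n\text{ odd}}\frac{2\zeta(n)}n(1-2^{1-n})\,x^n$$
shows that $\log Z$ is increasing and convex on $(0,1)$.

**Step 2: length and area.** Define a periodic metric by $\varrho=|\nabla\log|\Phi^{-1}||$ on each triangle. Continue the $\Phi$-image of each radius by reflection across the base. This gives disjoint curves from $z_i$ to its Voronoi neighbours, of total angular measure $2\pi$. Each curve leaves $D_i$, since its endpoint lies in another cell or in a translate of $D_i$.

By exhaustion we may assume that $D_i$ is smooth. Let $g_i$ be its Green function with pole $z_i$. Put $r_i=r(D_i,z_i)$ and $D_i^\delta=D_i\setminus B(z_i,\delta)$. Integrating along the curves gives, as $\delta\to0$,
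$$\int_{D_i^\delta}\varrho\,|\nabla g_i|\ge2\pi\log\frac{r_i}\delta+o(1).$$
Green's formula gives $\int_{D_i^\delta}|\nabla g_i|^2=2\pi\log(r_i/\delta)+o(1)$. Since $\varrho^2\ge2\varrho|\nabla g_i|-|\nabla g_i|^2$, we obtain
$$\int_{D_i^\delta}\varrho^2\ge2\pi\log\frac{r_i}\delta+o(1).$$

On a triangle with the $\delta$-disc about its apex removed, $\int\varrho^2=\pi x_\Delta\log(\rho_\Delta/\delta)+o(1)$. The $D_i$ are disjoint in $T$, so summing and letting $\delta\to0$ gives
$$2\sum_i\log r_i\le\sum_\Delta x_\Delta\log\rho_\Delta .$$

**Step 3: convexity.** The weights $x_\Delta/2k$ sum to one. By (15) and Jensen's inequality,
$$\frac1k\sum_i\log r_i^2\le\sum_\Delta\frac{x_\Delta}{2k}\Big(\log\frac{2|\Delta|}{\pi x_\Delta}-\log Z(x_\Delta)\Big)\le\log\frac{|T|}{\pi k}-\log Z\Big(\sum_\Delta\frac{x_\Delta^2}{2k}\Big).$$
There are at most $6k$ triangles, so Cauchy–Schwarz gives $\sum x_\Delta^2/2k\ge1/3$. The right side is therefore at most $\log(r_H^2|T|/k)$. The hexagonal tiling attains this value. ∎
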